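\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sz}{\mathrm{Sz}}
\newcommand{\Ree}{\mathrm{Ree}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Finite Simple Groups as Expanders\\ via Random Conjugates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that the non-abelian finite simple groups have generating
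sets of bounded size whose Cayley graphs are uniform expanders. The proof uses
no automorphic forms and no growth theorems, and it includes the Suzuki groups.
\end{abstract}

\section*{Introduction}

For a set $Y$ of vertices in a finite graph, write $\partial Y$ for the set of
vertices outside $Y$ with a neighbour in $Y$. The graph is an
\emph{$\ve$-expander} if $|\partial Y|\geq\ve|Y|$ whenever $Y$ contains at most
half of the vertices. We are concerned with the Cayley graphs $\Cay(G;S)$, in
which $x\in G$ is joined to $sx$ for each $s\in S$.

Babai, Kantor and Lubotzky~\cite{BKL} conjectured the following result.
Kassabov, Lubotzky and Nikolov~\cite{KLN} established it for all but the Suzuki
groups, which were settled later by Breuillard, Green and Tao~\cite{BGT}. The
purpose of this note is to give it a simple proof.

\begin{theorem}
\label{main}
There are effectively computable constants $k\in\N$ and $\ve>0$ with the
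following property: each non-abelian finite simple group $G$ is generated by a
set $S$ with $|S|\leq k$ such that $\Cay(G;S)$ is an $\ve$-expander.
\end{theorem}

The proof outlined in~\cite{KLN} occupies several papers. For $\SL_2(\F_q)$,
Lubotzky~\cite{Lub} combined Selberg's theorem with Ramanujan graphs which rest
on the work of Drinfeld. For $\SL_d(\F_q)$ with $d\geq3$, Kassabov~\cite{KSL}
used relative property (T) over free rings. The other groups of Lie type were
written as bounded products of these in~\cite{Nik} and~\cite{Lub}, and the
alternating groups were treated in~\cite{KSym} with the help of character
estimates for $\Sym(n)$.

Several of these steps have since been improved. The model theory
in~\cite{Lub} was removed in~\cite{LNS}, groups with property (T) covering the
groups of rank at least two were found in~\cite{EJ,EJK}, and Caprace and
Kassabov~\cite{CK} gave a much simpler construction for alternating groups.
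Rank one has remained difficult. No group with property (T) maps onto
infinitely many $\PSL_2(\F_q)$~\cite{EJK}, and the recent work~\cite{LSh} still
goes through Selberg's theorem and Ramanujan graphs. The other known
route~\cite{BGT,BGGT}, and the only one for the Suzuki groups, is the method of
Bourgain and Gamburd~\cite{BG}. It needs a growth theorem, the
Balog--Szemer\'edi--Gowers lemma, and non-concentration on proper subgroups.

\medskip

Our main observation is that it suffices to bound \emph{most} of the
eigenvalues. Suppose that, in each non-trivial irreducible representation, the
averaging operator of a pair $a,b\in G$ has only a proportion $|G|^{-c}$ of its
eigenvalues close to $1$. Then Schur's lemma shows that $O(1/c)$ random
conjugates of the pair give an expander (Lemma~\ref{random}). The hypothesis is
so weak that $a$ and $b$ need not generate $G$, and we verify it for all four
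families of rank one by counting the roots of a polynomial in one variable.

The passage to higher rank then needs neither property (T) nor the
decompositions of~\cite{Nik,Lub,LNS}. They are replaced by the fact that a
non-zero quadratic function on $\F_p^n$ is non-zero at a quarter of the points
or more. For the alternating groups we follow the construction of~\cite{CK}, in
a form which the preceding results allow us to prove in about a page. The price
of this simplicity is that our generators are not explicit and our constants
are poor.

No result on expansion or property (T) is assumed. Besides the classification
of the finite simple groups and textbook facts, we quote the centralizer orders
and minimal character degrees of the groups of rank one, Kesten's bound for the
free group, and the theorem of Liebeck and Pyber on products of Sylow
subgroups. Each is stated where it is used.

\medskip

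In \S\ref{sec:rep} we restate the problem in terms of unitary representations.
The groups of rank one are treated in \S\ref{sec:one}, the groups $\SL_d(\F_q)$
in \S\ref{sec:SL}, the remaining groups of Lie type in \S\ref{sec:Lie}, and the
alternating groups in \S\ref{sec:Alt}.

\section{Almost invariant vectors}
\label{sec:rep}

Let $G$ be a finite group. All representations are unitary and finite
dimensional, and $\E$ denotes a uniform average. For $X\subseteq G$ and a vector
$v$ in a representation of $G$ put
$$
\delta_X(v)=\max_{x\in X}\|xv-v\|.
$$
If $H$ is a subgroup, then $P_H=\E_{h\in H}\,h$ is the orthogonal projection
onto the $H$-fixed vectors, and
\begin{equation}
\label{proj}
\|v-P_Hv\|\leq\delta_H(v)\leq2\|v-P_Hv\|.
\end{equation}

Say that $X$ is \emph{$C$-controlled} in $G$ if there is $S\subseteq G$ with
$|S|\leq C$ such that $\delta_X(v)\leq C\delta_S(v)$ for every vector $v$ in
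every representation of $G$. We say \emph{controlled} when $C$ is an absolute
constant, and a group is called controlled if it is controlled in itself. The
word ``bounded'' also refers to absolute constants, and all such constants below
are effective.

The first two of the following rules hold because
$\delta_{XY}\leq\delta_X+\delta_Y$, and the third follows by pulling back
representations. They are the usual bounded generation arguments
of~\cite{Sh,KLN}, and we use them without comment.
\begin{enumerate}
\item Sets of bounded size are controlled. So are subsets of controlled sets,
and unions and products of boundedly many controlled sets.
\item If $X$ is controlled, so is any one conjugate of $X$. If a subgroup $K$ is
also controlled, so is $\bigcup_{g\in K}gXg^{-1}\subseteq KXK$.
\item If $X$ is controlled in $G$ and $\vp:G\to G_1$ is a homomorphism, then
$\vp(X)$ is controlled in $G_1$.
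\end{enumerate}

By the next standard fact, Theorem~\ref{main} will follow once we show that the
non-abelian finite simple groups are controlled.

\begin{proposition}
\label{exp}
If $\delta_G\leq C\delta_S$ in all representations of $G$, then $S$ generates
$G$ and $\Cay(G;S)$ is a $1/(2C^2)$-expander.
\end{proposition}

\begin{proof}
Let $v\in\ell^2(G)$ be the indicator function of a set $Y$ with
$|Y|\leq|G|/2$. Then $\E_g\|gv-v\|^2=2|Y|(1-|Y|/|G|)\geq|Y|$. Hence some
$s\in S$ satisfies $2|sY\setminus Y|=\|sv-v\|^2\geq|Y|/C^2$. Since an expander
is connected, $S$ generates $G$.
\end{proof}

Large abelian subgroups will be handled by a Fourier argument, in the spirit of
Alon, Lubotzky and Wigderson~\cite{ALW}.

\begin{lemma}
\label{abelian}
Let $X\leq A$ be abelian subgroups of $G$, and let $K\leq G$ normalize $A$.
Suppose that each non-trivial character of $A$ is trivial on $gXg^{-1}$ for at
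most a proportion $\theta$ of the elements $g\in K$. Then
\begin{equation}
\label{avg}
\E_{g\in K}\|P_{gXg^{-1}}u\|^2\leq\theta\|u\|^2
\qquad\text{whenever }P_Au=0.
\end{equation}
If moreover $\theta\leq7/8$ and both $X$ and $K$ are controlled, then $A$ is
controlled.
\end{lemma}

\begin{proof}
Decompose $u$ according to the characters of $A$. The projection
$P_{gXg^{-1}}$ keeps exactly the components whose character is trivial on
$gXg^{-1}$, which gives~\eqref{avg}. For any $v$, take $u=v-P_Av$. Then
$u-P_{gXg^{-1}}u=v-P_{gXg^{-1}}v$, so
$$
(1-\theta)\|v-P_Av\|^2\leq\E_{g\in K}\|v-P_{gXg^{-1}}v\|^2\leq\delta_{KXK}(v)^2 .
$$
Now apply~\eqref{proj}.
\end{proof}

In our applications $A$ is an elementary abelian $p$-group, and we view its
characters as additive maps $\xi:A\to\F_p$. The hypothesis will always come from
the following fact.

\begin{lemma}
\label{quad}
Let $f:\F_p^n\to\F_p$ be a non-zero function given by a polynomial of degree at
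most $2$. The proportion of points at which $f$ vanishes is at most
$\min(2/p,\,3/4)$.
\end{lemma}

\begin{proof}
The bound $2/p$ is the Schwartz--Zippel lemma, so let $p=2$. The claim is clear
if $f$ is affine. Otherwise there are $a,b$ with
$f(x)+f(x+a)+f(x+b)+f(x+a+b)=1$ for all $x$, and one of the four terms is
non-zero.
\end{proof}

\section{Groups of rank one via random conjugates}
\label{sec:one}

For $a,b\in G$, the element $M=\frac14(a+a^{-1}+b+b^{-1})$ acts in each
representation as a self-adjoint operator with eigenvalues in $[-1,1]$. We count
eigenvalues with multiplicity.

\begin{lemma}
\label{random}
Suppose that in every non-trivial irreducible representation of $G$ at most a
proportion $\alpha$ of the eigenvalues of $M$ exceed $19/20$. If
$\alpha^N|G|\leq1/4$, then there are $N$ conjugates of $\{a,b\}$ whose union $S$
satisfies $\delta_G\leq13N\delta_S$.
\end{lemma}

\begin{proof}
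In any representation, let $P$ be the spectral projection of $M$ for the
eigenvalues above $19/20$. Choose $g_1,\ldots,g_N\in G$ independently and
uniformly, and put $P_i=g_iPg_i^{-1}$ and $T=P_1P_2\cdots P_N$.

Let $V$ be a non-trivial irreducible representation. By Schur's lemma, $\E P_i$
acts on $V$ as the scalar $\alpha_V=\tr P/\dim V\leq\alpha$. Averaging over
$g_1$, then over $g_2$, and so on, we obtain
$$
\E\,\tr(T^*T)=\E\,\tr(P_N\cdots P_2P_1P_2\cdots P_N)=\alpha_V^N\dim V.
$$
The sum of these numbers over all such $V$ is at most $\alpha^N|G|\leq1/4$. We
can therefore fix the $g_i$ so that $\|T\|\leq1/2$ in all non-trivial
irreducible representations at once. Let $S=\bigcup_ig_i\{a,b\}g_i^{-1}$.

Now let $v$ be a vector in any representation. Subtracting $P_Gv$ changes
neither $\delta_G(v)$ nor $\delta_S(v)$, so assume that $P_Gv=0$. Then
$\|Tv\|\leq\frac12\|v\|$. Since $1-M\geq\frac1{20}(1-P)$, we have
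$$
\tfrac1{20}\|v-P_iv\|^2\leq\langle(1-g_iMg_i^{-1})v,v\rangle\leq\tfrac12\delta_S(v)^2 .
$$
Finally $v-Tv=\sum_iP_1\cdots P_{i-1}(v-P_iv)$, and hence
\[
\delta_G(v)\leq2\|v\|\leq4\|v-Tv\|\leq4\sqrt{10}\,N\delta_S(v).\qedhere
\]
\end{proof}

Random conjugates and character bounds are used in~\cite{GLPS} to obtain product
decompositions, and a projection is averaged by Schur's lemma in~\cite{LSh} to
bound an angle between fixed spaces. The point of Lemma~\ref{random} is to
conjugate a \emph{spectral} projection, which produces a spectral gap.

\begin{theorem}
\label{rankone}
The groups $\SL_2(\F_q)$ and $\SU_3(q)$, the Suzuki groups
$\Sz(q)={}^2B_2(q)$ and the Ree groups $\Ree(q)={}^2G_2(q)$ are controlled.
\end{theorem}

We shall count eigenvalues by a trace, as in~\cite{SX,BG}, and exclude short
relations by counting roots, as in~\cite{GHSSV,BGT}.

\begin{proof}
Let $G$ be one of these groups. As $|G|\leq q^8$, we may assume that $q$ is
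large. If $G=\Sz(q)$, let $H=G$, in its natural representation in
$\SL_4(\F_q)$. Otherwise let $H=\SL_2(\F_q)$. Let $\vp:H\to G$ be the identity
map, the standard embedding $\SL_2(\F_q)\cong\SU_2(q)\leq\SU_3(q)$, or the map
onto the subgroup $\PSL_2(\F_q)$ of an involution centralizer in $\Ree(q)$.

Call $x\in H$ \emph{good} if $\tr x\neq\pm2$. For such $x$ we have
$\vp(x)\neq1$. In $\SL_2$ and $\SU_3$ the eigenvalues of $\vp(x)$ are distinct,
so its centralizer is a torus. We use the following classical bounds, for good
$x$ and non-trivial irreducible characters $\chi$ of $G$ (see~\cite{Suz,Ward}
for the last two centralizer bounds, and~\cite{LS} for the degrees):
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccc}
G&\SL_2(\F_q)&\SU_3(q)&\Sz(q)&\Ree(q)\\ \hline
|C_G(\vp(x))|\leq&q+1&(q+1)^2&q^2&q^3\\
\chi(1)\geq&(q-1)/2&q(q-1)&(q-1)\sqrt{q/2}&q(q-1)
\end{array}
$$
Since $|\chi(g)|^2\leq|C_G(g)|$ by the orthogonality relations,
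\begin{equation}
\label{ratio}
|\chi(\vp(x))|\leq3q^{-1/2}\chi(1)\qquad\text{for all good }x.
\end{equation}

Next we find two elements of $H$ in which most short words are good. We need
diagonal matrices $h(t)\in H$, for $t\in\F_q^*$, and a matrix $u\in H$ such that
all four corner entries of $u$ and of $u^{-1}$ are non-zero. In $\SL_2(\F_q)$
take
$$
h(t)=\diag(t,t^{-1}),\qquad u=\begin{pmatrix}1&1\\c&1+c\end{pmatrix},\quad c\neq0,-1.
$$
In $\Sz(q)$, where $q=2r^2$, take
$$
h(t)=\diag(t^{1+r},t^r,t^{-r},t^{-1-r}),\qquad
u=u^{-1}=\begin{pmatrix}1&1&0&1\\1&0&1&0\\1&0&0&1\\1&1&1&1\end{pmatrix}.
$$
(In terms of the standard generators~\cite[XI.3]{HB}, $h(t)$ is the diagonal
generator, and $u$ is the antidiagonal involution conjugated by $S(0,1)$.) Let
$e$ be the largest exponent in $h(t)$, so that $e\leq\sqrt q$. Put $a=h(t)$ and
$b=uh(t)u^{-1}$.

Let $w$ be a non-trivial element of the free group on two letters, of cyclically
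reduced length $\ell$. Then $\tr w(a,b)$ is a Laurent polynomial in $t$ with
exponents in $[-e\ell,e\ell]$. We claim that its coefficient of $t^{e\ell}$ is
non-zero. This is clear if $w$ is conjugate to a power of a letter. Otherwise we
may assume that $w(a,b)=a^{i_1}b^{j_1}\cdots a^{i_s}b^{j_s}$ with all exponents
non-zero. For $i\neq0$ the leading term of $h(t)^i$ is $t^{e|i|}E_i$, where
$E_i$ is the first diagonal matrix unit if $i>0$ and the last one if $i<0$. So
the coefficient is
$$
\tr(E_{i_1}uE_{j_1}u^{-1}\cdots E_{i_s}uE_{j_s}u^{-1}),
$$
a product of corner entries of $u^{\pm1}$. This proves the claim. It follows
that $w(a,b)$ is good for all but at most $4e\ell$ values of $t\in\F_q^*$.

Let $n=\lceil2\ln q\rceil$. By Kesten's bound~\cite{Kes}, a random product of
$2n$ letters and inverse letters is trivial in the free group of rank two with
probability at most $(3/4)^n\leq q^{-1/2}$. Averaging over $t$, we can fix $t$
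so that a random product of $2n$ factors $a^{\pm1},b^{\pm1}$ fails to be good
with probability at most $q^{-1/2}+8n\sqrt q/(q-1)$.

Let $M$ be the operator attached to $\vp(a),\vp(b)$. Let $V$ be a non-trivial
irreducible representation of $G$, in which a proportion $\alpha_V$ of the
eigenvalues of $M$ exceed $19/20$. Expanding $M^{2n}$ and using~\eqref{ratio},
we get
$$
\alpha_V\Bigl(\frac{19}{20}\Bigr)^{2n}\leq\frac{\tr M^{2n}}{\dim V}
\leq\frac{4}{\sqrt q}+\frac{8n\sqrt q}{q-1}.
$$
As $(20/19)^{2n}\leq2q^{0.21}$, this gives $\alpha_V\leq q^{-1/4}$ for large
$q$. So Lemma~\ref{random} applies with $N=36$.
\end{proof}

\section{$\SL_d(\F_q)$ via matrices of rank one}
\label{sec:SL}

\begin{theorem}
\label{SLd}
The groups $\SL_d(\F_q)$, for all $d\geq2$ and all $q$, are controlled.
\end{theorem}

We borrow from~\cite{KLN,Lub} the use of $\SL_2$ over an extension field, and
from~\cite{KSL} the use of block elimination.

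\begin{proof}
Assume first that $d=2m$, where $m\geq4$ is even. For $z\in\Mat_m(\F_q)$ put
$$
u(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
l(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
$$
We begin by showing that the group $A$ of all $u(z)$ is controlled. Restriction
of scalars makes $J=\SL_2(\F_{q^{m/2}})$ a subgroup of $\SL_m(\F_q)$ which is
transitive on non-zero vectors. Let $E_{11}$ be the first matrix unit, and put
$$
K=\{\diag(g,(h^{\mathsf T})^{-1}):g,h\in J\},\qquad X=u(\F_qE_{11}).
$$
Both are controlled by Theorem~\ref{rankone}, since $K\cong J\times J$ and $X$
lies in a copy of $\SL_2(\F_q)$. A random element of $K$ conjugates $u(E_{11})$
to $u(xy^{\mathsf T})$, where $x$ and $y$ are independent uniform non-zero column
vectors. These conjugates generate $A$. So if $\xi:A\to\F_p$ is a non-trivial
character, then $\xi(u(xy^{\mathsf T}))$ is a non-zero quadratic function of
$(x,y)$ over $\F_p$. It vanishes when $x=0$ or $y=0$, so by Lemma~\ref{quad} it
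is non-zero on at least a quarter of the pairs of non-zero vectors. By
Lemma~\ref{abelian}, $A$ is controlled. So is its conjugate, the group of all
$l(z)$.

For $x\in\GL_m(\F_q)$ let $D(x)=\diag(x,x^{-1})$ and $w(x)=u(x)l(-x^{-1})u(x)$.
The identities
$$
D(x)=w(x)w(-1),\qquad \diag(1,xyx^{-1}y^{-1})=D(x^{-1})D(y^{-1})D(yx)
$$
show that the set of all $D(x)$ is controlled, and so is the set $\Sigma$ of
commutators in $L=\diag(1,\SL_m(\F_q))$. In an irreducible representation $V$ of
$L$, two applications of Schur's lemma give
$\E_{x,y\in L}\,xyx^{-1}y^{-1}=(\dim V)^{-2}$. Since $L$ is perfect, this is at
most $1/4$ unless $V$ is trivial. Hence
$\frac34\|v-P_Lv\|\leq\delta_\Sigma(v)$ in every representation, and $L$ is
controlled.

Now take an element of $\SL_{2m}(\F_q)$, with upper left block $\alpha$ and
lower left block $\gamma$. Then $\gamma$ is injective on $\ker\alpha$. Choose $z$
which is injective on $\gamma(\ker\alpha)$ and whose image is a complement to
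the image of $\alpha$. Left multiplication by $u(z)$ replaces $\alpha$ by the
invertible matrix $\alpha+z\gamma$. Two more block operations make the matrix
block diagonal, and multiplication by some $D(x)$ puts it in $L$. Thus
$\SL_{2m}(\F_q)$ is a product of five controlled sets.

Every $d\geq2$ exceeds either $2$ or one of the dimensions just treated by at
most $5$. It therefore remains to pass from $d$ to $d+1$. In $\SL_{d+1}(\F_q)$
let $H=\diag(\SL_d(\F_q),1)$, and let $B$ and $R$ be the groups of unitriangular
matrices which differ from the identity only in the last column and only in the
last row, respectively. The non-identity elements of $B$ form one orbit under
conjugation by $H$, and likewise for $R$. So if $H$ is controlled, then $B$ and
$R$ are too. Given a matrix in $\SL_{d+1}(\F_q)$, successive left
multiplications by elements of $B$, $R$ and $B$ create a non-zero entry above
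the lower right corner, make that corner $1$, and clear the entries above it.
Hence $\SL_{d+1}(\F_q)=BRBHR$.
\end{proof}

\section{The other groups of Lie type}
\label{sec:Lie}

We count the Tits group among the sporadic groups.

\begin{theorem}
\label{Lie}
The finite simple groups of Lie type are controlled.
\end{theorem}

\begin{proof}
Let $G$ have characteristic $p$ and (twisted) rank $m$. Liebeck and
Pyber~\cite[Theorem D]{LP} proved that $G$ is a product of $25$ Sylow
$p$-subgroups. As in~\cite{Nik}, this lets us concentrate on one Sylow
$p$-subgroup $U$: it suffices to show that $U$ is controlled in $G$.

Recall that $U$ is the product of the positive root subgroups, whose number is
bounded in terms of $m$. Each root subgroup lies, together with its opposite, in
a homomorphic image of one of the groups in Theorem~\ref{rankone}. The same
holds in the quasisimple classical groups (see~\cite{Car} or~\cite{GLS}). So
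every root subgroup is controlled. This settles the case $m\leq8$, which
includes all exceptional groups.

By Theorem~\ref{SLd}, we are left with the groups $\mathrm{Sp}$, $\SU$ and
$\Omega$ of a non-degenerate space of Witt index $m>8$ over a finite field $F$.
(Odd dimensional orthogonal groups in characteristic $2$ are regarded as
symplectic.) We work in the matrix group. Write the space as
$W\oplus W_0\oplus W'$, where $W$ and $W'$ are totally singular of dimension
$m$, with dual bases, and $W_0=(W\oplus W')^\perp$ is anisotropic, of dimension
$j\leq2$. Let $*$ denote the transpose, or the conjugate transpose in the
unitary case. The stabilizer of $W$ contains the controlled subgroup
$$
L=\{\diag(g,1,(g^*)^{-1}):g\in\SL_m(F)\}.
$$
If $Q$ is the unipotent radical of this stabilizer, then $LQ$ contains a Sylow
$p$-subgroup, so it is enough to control $Q$. Its elements have the form
$$
\begin{pmatrix}1&x&z\\0&1&x'\\0&0&1\end{pmatrix},
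$$
where $x'$ is determined by $x$, and $L$ acts by $(x,z)\mapsto(gx,gzg^*)$. The
block $x$ defines a homomorphism from $Q$ onto $\Mat_{m\times j}(F)$. The block
$z$ identifies its kernel $Z$ with the additive group of symmetric,
skew-Hermitian or alternating $m\times m$ matrices, in the symplectic, unitary
and orthogonal cases respectively.

Let $X\leq Z$ consist of the matrices supported in the upper left $2\times2$
block. It lies in a product of at most three root subgroups, so it is
controlled. Its conjugate by $g$ consists of the matrices $yzy^*$, where $z$ is
a $2\times2$ matrix of the relevant kind and $y$ is formed by the first two
columns of $g$. These conjugates generate $Z$, as one sees by taking pairs of
standard basis vectors for $y$.

Given a non-trivial character $\xi:Z\to\F_p$, we can therefore fix $z$ so that
$y\mapsto\xi(yzy^*)$ is a non-zero function on $\Mat_{m\times2}(F)$. It is
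quadratic over $\F_p$, so it is non-zero for at least a quarter of all $y$. The
proportion of $y$ of rank less than $2$ is at most $|F|^{-m}+|F|^{1-m}<1/8$, and
a random $g$ gives a uniform $y$ of rank $2$. Thus Lemma~\ref{abelian} applies
with $K=L$ and $\theta=7/8$, and $Z$ is controlled.

Finally, for $1\leq i\leq j$ choose an element of $Q$ whose block $x$ is
non-zero in exactly the $i$-th column. Let $Y_i$ consist of its $L$-conjugates
and the identity. Each $Y_i$ is controlled, and $Q=Y_1\cdots Y_jZ$ because
$\SL_m(F)$ is transitive on non-zero vectors.
\end{proof}

\section{The alternating groups}
\label{sec:Alt}

\begin{theorem}
\label{Alt}
The groups $\Alt(n)$ are controlled.
\end{theorem}

Let $p\geq19$ be a prime. Let $X_1$, $X_2$ and $X_3$ be the groups of
permutations of $\F_p^3$ which send $(x,y,z)$ to
$$
(x+f(y),y,z),\qquad(x,y+f(z),z),\qquad(x,y,z+f(x))
$$
respectively, where $f$ runs over the polynomials of degree at most $2$. Let
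$\Gamma$ be the group they generate. This is an affine version of the
construction of Caprace and Kassabov~\cite{CK}, and the plan of the next two
lemmas is theirs. Allowing constant terms lets us identify $\Gamma$ by writing
down a $3$-cycle, and Lemma~\ref{abelian} supplies the estimate of angles.

The group $\Gamma$ contains the translations and the elementary matrices in
positions $(1,2)$, $(2,3)$ and $(3,1)$. So it contains
$\F_p^3\rtimes\SL_3(\F_p)$, and in particular it is $2$-transitive. For a
function $F$ on $\F_p^2$, write $[F]$ for the permutation
$(x,y,z)\mapsto(x+F(y,z),y,z)$.

\begin{lemma}
\label{gen}
$\Gamma=\Alt(\F_p^3)$.
\end{lemma}

\begin{proof}
The generators have odd order, so they are even. The functions $F$ with
$[F]\in\Gamma$ form a vector space $\mathcal F$. By conjugation, $\mathcal F$ is
invariant under every substitution in $(y,z)$ which, acting trivially on $x$,
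belongs to $\Gamma$. It contains $y^2$, hence $z^2$ and $(y+z)^2$, and hence
$yz$.

Suppose that $f(y)\in\mathcal F$. Conjugating $[f(y)]$ by
$(x,y,z)\mapsto(-z,y,x)$, we see that the substitution $z\mapsto z+f(y)$ belongs
to $\Gamma$. So $\mathcal F$ contains $y(z+f(y))-yz=yf(y)$. By induction it
contains all functions of $y$, including the indicator function $\eta(y)$ of
$0$. By cyclic symmetry, the substitution $y\mapsto y-\eta(z)$ belongs to
$\Gamma$, and therefore so does
$$
\sigma=[\eta(y)-\eta(y-\eta(z))].
$$
The support of $\sigma$ is $\F_p\times\{0,1\}\times\{0\}$. Its conjugate by
$(x,y,z)\mapsto(-z,y+1,x)$ has support $\{0\}\times\{1,2\}\times\F_p$. These
supports have exactly one common point, so the commutator of the two
permutations is a $3$-cycle. By Jordan's theorem, a primitive group with a
$3$-cycle contains the alternating group.
\end{proof}

The next lemma is a case of the angle criterion of~\cite{DJ,EJ}. We prove it by
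squaring a sum of projections, as in~\cite{FNW}.

\begin{lemma}
\label{angle}
$\delta_\Gamma\leq6\,\delta_{X_1\cup X_2\cup X_3}$ in every representation of
$\Gamma$.
\end{lemma}

\begin{proof}
Write $P_i=P_{X_i}$ and $T_{ij}=2-P_i-P_j$. We claim that
$T_{ij}^2\geq\frac23T_{ij}$ for $i\neq j$. By symmetry it suffices to treat
$T_{12}$. This operator kills the vectors fixed by $\langle X_1,X_2\rangle$, so
we need only show that $T_{12}\geq\frac23$ in a representation of
$\langle X_1,X_2\rangle$ with no non-zero fixed vectors.

The $X_2$-conjugates of $[f(y)]\in X_1$ are the permutations $[f(y-h(z))]$ with
$\deg h\leq2$. As $f$ and $h$ vary, they generate an elementary abelian
$p$-group $A$ normalized by $X_2$. If $\xi:A\to\F_p$ is a non-trivial character,
then for some $f$ the function $h\mapsto\xi([f(y-h(z))])$ is non-zero. Extending
$\xi$ linearly to all functions of $(y,z)$, we see that it is a polynomial of
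degree at most $2$ in the coefficients of $h$. So~\eqref{avg} holds for $X=X_1$
and $K=X_2$, with $\theta=2/p<1/9$.

If $u$ is fixed by $X_2$, then $P_Au$ is fixed by both $X_1$ and $X_2$, and so
$P_Au=0$. Also $\|P_{gX_1g^{-1}}u\|=\|P_1u\|$ for $g\in X_2$. Thus~\eqref{avg}
gives $\|P_1u\|\leq\frac13\|u\|$. For any $v$ it follows that
$|\langle P_1v,P_2v\rangle|\leq\frac13\|P_1v\|\|P_2v\|$, whence
$$
\|(P_1+P_2)v\|^2\leq\tfrac43\bigl(\|P_1v\|^2+\|P_2v\|^2\bigr)
=\tfrac43\langle(P_1+P_2)v,v\rangle .
$$
So $P_1+P_2\leq\frac43$, which proves the claim.

Now let $\Delta=\sum_i(1-P_i)$, in any representation of $\Gamma$. Then
$$
\Delta^2=\sum_{i<j}T_{ij}^2-\Delta\geq\tfrac23\cdot2\Delta-\Delta=\tfrac13\Delta,
$$
so the non-zero eigenvalues of $\Delta$ are at least $1/3$. The kernel of
$\Delta$ is the space of $\Gamma$-fixed vectors. Hence
$\|v-P_\Gamma v\|^2\leq3\langle\Delta v,v\rangle=3\sum_i\|v-P_iv\|^2$, and the
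lemma follows from~\eqref{proj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Alt}]
The subgroup $\SL_3(\F_p)$ of $\Gamma$ is controlled by Theorem~\ref{SLd}, and
its element $\diag(c,1,c^{-1})$ conjugates $[y^i]$ to $[cy^i]$. So the three sets
$\{[cy^i]:c\in\F_p\}$, for $i=0,1,2$, are controlled, and so is their product
$X_1$. The same holds for $X_2$ and $X_3$. By Lemmas~\ref{gen} and~\ref{angle},
$\Alt(p^3)$ is controlled.

For general $n$ we may assume that $n\geq40^3$. Bertrand's postulate gives a
prime $p\geq19$ with $n/8\leq p^3\leq n$. So $\Alt(Y)$ is controlled in $\Alt(n)$
for each set $Y$ of at most $n/8$ points. Divide $\{1,\ldots,n\}$ into $20$
blocks $B_i$ of size at most $\lceil n/20\rceil$, and put
$Y_{ij}=B_i\cup B_j\cup\{1,2\}$, so that $|Y_{ij}|\leq n/8$.

Every permutation is a product of two permutations of order at most $2$. Each of
these lies in $\prod_{i<j}\Sym(Y_{ij})$, as one sees by grouping its disjoint
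transpositions. The transposition $\tau=(1\,2)$ normalizes every $\Alt(Y_{ij})$,
and $\Sym(Y_{ij})=\Alt(Y_{ij})\langle\tau\rangle$. Moving all the factors $\tau$
to the right and comparing signs, we obtain
$$
\Alt(n)=\Bigl(\prod_{i<j}\Alt(Y_{ij})\Bigr)^2,
$$
a product of $380$ controlled subgroups.
\end{proof}

By the classification, Theorems~\ref{Lie} and~\ref{Alt} cover all non-abelian
finite simple groups apart from the sporadic ones, which have bounded order and
so are controlled. Theorem~\ref{main} now follows from Proposition~\ref{exp}.

\end{document}
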